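\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hmargin={3.2cm,3.2cm},vmargin={3.3cm,3.3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Av}{\mathbb E}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[Coarse embedding for graphical small cancellation groups]{Coarse embedding and compression for graphical small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a graphical $C'(1/6)$ small cancellation group embeds coarsely into Hilbert space if and only if its defining graphs do. The same holds for $L^p$-spaces and for uniformly convex Banach spaces. When the defining graphs have unbounded girth and all degrees at least three, we show that the group and the graphs have the same $L^p$-compression, for every $1\leq p<\infty$. We also prove that an expander which embeds weakly into the group already embeds weakly into the defining graphs. Our embedding theorem removes the wall and lacunarity hypotheses under which Arzhantseva and Osajda \cite{AO14} and Osajda \cite{Osa20} obtained coarse embeddings of such groups.
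\end{abstract}
\maketitle

\section{Introduction}

Yu proved the coarse Baum--Connes conjecture for spaces of bounded geometry that embed coarsely into Hilbert space \cite{Yu00}. Shortly afterwards, Gromov constructed finitely generated groups that admit no such embedding \cite{Gro03}. His idea was to label the edges of a sequence of expanders by generators, and to impose the words written on closed paths as relations. If the labelling of a sequence of graphs satisfies the graphical small cancellation condition $C'(1/6)$, then the graphs embed isometrically into the resulting group, see \cite{Oll06,GS18}. Osajda showed in \cite{Osa20} that many sequences of graphs with large girth admit such a labelling. In this way, every obstruction to embedding the graphs becomes an obstruction to embedding the group.

The converse problem is whether the group embeds coarsely as soon as the graphs do. As far as we know, it has been solved only in special cases. For classical $C'(1/6)$ groups, where the graphs are cycles, Arzhantseva and Osajda proved the Haagerup property \cite{AO15}, and Sledd proved that the Assouad--Nagata dimension is at most two \cite{Sle}. For more general graphs, coarse embeddings were obtained in \cite{AO14,Osa20} from systems of walls that satisfy a lacunarity condition. These results turn graphs of the kind found by Arzhantseva, Guentner and \v{S}pakula \cite{AGS12} into coarsely embeddable groups without property A. Walls give the Haagerup property as well. For that reason they cannot solve the general problem, since there are infinite graphical small cancellation groups with property (T), see \cite{OW07}.

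The analogous problem for relatively hyperbolic groups was solved by Dadarlat and Guentner \cite{DG07}, and quantitatively by Hume \cite{Hum15}. In that setting, distinct peripheral cosets have uniformly bounded overlaps. In a graphical small cancellation group, the overlaps between copies of the defining graphs are in general unbounded, and infinitely many copies can pass through one edge.

We solve the problem for all graphical $C'(1/6)$ groups defined by finite graphs. We first show that the Cayley graph embeds, with a universal bound on the distortion, into the $\ell^1$-sum of the space $\ell^1$ and of copies of the defining graphs (theorem \ref{thm:structure}). From this we deduce that the group embeds coarsely into Hilbert space, into $L^p$ or into a uniformly convex space if and only if the graphs do (theorem \ref{thm:main}). We then compute the $L^p$-compression of the group for graphs of unbounded girth and minimal degree at least three, and we show that the group contains no weakly embedded expanders other than those in the graphs. Finally, we apply our results to homology covers and to the Baum--Connes assembly map.

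The proof builds the Cayley graph by attaching the copies of the defining graphs one after the other, each along a small tree. To find a suitable order we use the systolic geometry of their nerve, which was established by Osajda and Prytu{\l}a \cite{OP18}. Each new copy retracts onto its attaching tree, and the retraction strictly shortens the new edges for a suitable weighted length. The Lipschitz estimate then reduces to a geometric series. A similar use of slack appears in the work of Gupta, Newman, Rabinovich and Sinclair on outerplanar graphs \cite{GNRS04}. Decompositions of Lipschitz functions along successive retractions are familiar from the theory of Lipschitz-free spaces, see \cite{HN17,DK22}.

\section{The Cayley graph of a graphical small cancellation group}

In this section, we compare the Cayley graph of a graphical small cancellation group with its defining graphs. The result is theorem \ref{thm:structure}, and it is the only statement about the Cayley graph that we need later, apart from the fact that the defining graphs embed isometrically.

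We regard a connected graph as a geodesic space in which every edge has length one. An \emph{arc} is an injective path, and $\len(\alpha)$ denotes the length of a path $\alpha$. Subtrees may end in the interior of an edge, and the diameter of a subtree is always measured inside that subtree.

For the rest of the paper, $S$ is a finite set and $\Theta$ is a disjoint union of at most countably many finite connected simple graphs $\Theta_n$, in which all degrees are at least two. Every edge of $\Theta$ is oriented and labelled by a letter of $S$, and every letter occurs. No vertex has two outgoing edges, or two incoming edges, with the same label.

\begin{defi}
The group $G(\Theta)$ is generated by $S$, and its relations are the words that are read on closed edge paths in $\Theta$. An edge path without backtracking is a \emph{piece} if its word can also be read on a second path, which is not the image of the first one under a label-preserving automorphism of $\Theta$. We say that $\Theta$ satisfies $C'(1/6)$ if, for every $n$, every piece in $\Theta_n$ is shorter than one sixth of the girth of $\Theta_n$.
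\end{defi}

We assume throughout that $\Theta$ satisfies $C'(1/6)$. We write $G=G(\Theta)$, and we denote by $(X,d)$ the Cayley graph of $G$ with respect to $S$. A \emph{relator} is a subgraph of $X$ that is the image of some $\Theta_n$ under a label-preserving map. There are at most countably many relators, and they cover $X$. We write $d_R$ for the path metric of a relator $R$, and $g(R)$ for its girth.

\begin{theo}\label{thm:structure}
There exist a map $b:X\to\ell^1$ and, for every relator $R$, a map $c_R:X\to R$, such that the following hold for all $x,y\in X$:
\begin{itemize}
\item[$1)$] $c_R(x)=c_R(y)$ for all but finitely many $R$;
\item[$2)$] $\displaystyle\norm{b(x)-b(y)}_1+\sum_R d_R(c_R(x),c_R(y))\leq 90\,d(x,y)$;
\item[$3)$] $\displaystyle\norm{b(x)-b(y)}_1+\max_R d_R(c_R(x),c_R(y))\geq \tfrac1{14}\,d(x,y)$.
\end{itemize}
\end{theo}

The upper bound involves a sum and the lower bound a maximum. This will allow us to combine embeddings of the relators in any $\ell^p$-norm.

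We begin with the facts from small cancellation theory that the proof needs. Fix a relator $R_0$ and a vertex $o\in R_0$. The \emph{level} of a relator $R$ is the least $k$ for which there are relators $R_0,R_1,\ldots,R_k=R$ such that consecutive ones meet. A \emph{parent} of a relator $R$ of level $k$ is a relator of level $k-1$ that meets $R$.

\begin{pro}[\cite{Oll06,GS18,OP18,JS06}]\label{pro:known}
The following statements hold.
\begin{itemize}
\item[$1)$] Every label-preserving map $\Theta_n\to X$ is an isometric embedding.
\item[$2)$] If two distinct relators $R$ and $R'$ meet, then $R\cap R'$ is a tree of diameter less than $g(R)/6$.
\item[$3)$] Three relators that meet pairwise have a common vertex.
\item[$4)$] Any two parents of a relator meet.
\item[$5)$] If two relators of the same positive level meet, then they have a common parent.
\end{itemize}
\end{pro}

Statement (1) is proved in \cite{Oll06}, and in the presence of automorphisms in \cite[Section 2]{GS18}. Statements (2) and (3) are in \cite[Section 6]{OP18}; the bound on the diameter holds because an edge path without backtracking in $R\cap R'$ is a piece. By \cite[Section 7]{OP18}, the nerve of the family of relators is a systolic complex. Statements (4) and (5) are the projection lemma for systolic complexes \cite[Section 7]{JS06}, applied to a vertex and to an edge of a sphere. It is enough to know all this for finite $\Theta$, because any finite configuration of relators lifts to the group defined by sufficiently many of the $\Theta_n$.

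We use repeatedly that pairwise meeting closed subtrees of a finite tree have a common point. We also use the following observation.

\begin{lem}\label{lem:nbhd}
Let $T$ be a subtree of diameter $\delta$ in a relator $R$, and suppose that $\delta+2t<g(R)$. Then the closed $t$-neighborhood of $T$ in $R$ is a tree of diameter at most $\delta+2t$.
\end{lem}
\begin{proof}
Lift $T$ to the universal cover of $R$. The closed $t$-neighborhood of the lift is a tree of diameter at most $\delta+2t$, and it maps onto the closed $t$-neighborhood of $T$. This map is injective, since distinct lifts of one point are at distance at least $g(R)$.
\end{proof}

The next lemma is a known property of $7$-systolic complexes, see \cite{Osa08}. We include the short proof.

\begin{lem}\label{lem:nested}
If two relators of the same level meet, then the set of parents of one of them contains the set of parents of the other.
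\end{lem}
\begin{proof}
Call a cyclic sequence of distinct relators $Q_1,\ldots,Q_m$ a \emph{ring} if two of them meet exactly when they are consecutive. We first show that there is no ring with $4\leq m\leq6$ whose members all meet a further relator $W$. Otherwise, choose vertices $v_i\in W\cap Q_i\cap Q_{i+1}$, and let $\alpha_i$ be the arc from $v_{i-1}$ to $v_i$ in $W\cap Q_i$. The union of these arcs has total length less than $g(W)$, so it is a tree. Its subtrees $\alpha_1$, $\alpha_2$ and $\alpha_3\cup\ldots\cup\alpha_m$ meet pairwise and have no common point, which is impossible.

Now let $U$ and $V$ be relators of level $k$ that meet. Suppose that $A$ is a parent of $U$ but not of $V$, and that $B$ is a parent of $V$ but not of $U$. Then $k\geq2$. Let $W$ be a common parent of $U$ and $V$. It meets both $A$ and $B$. Hence $A$ and $B$ are disjoint, since otherwise $A,U,V,B$ would be a ring.

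Choose a common parent $A'$ of $A$ and $W$, and a common parent $B'$ of $B$ and $W$. They have level $k-2$, so they meet neither $U$ nor $V$. If one of them meets both $A$ and $B$, then it completes $A,U,V,B$ to a ring of length five. Otherwise $A'$ and $B'$ are distinct. They meet because they are parents of $W$, and so $A,U,V,B,B',A'$ is a ring of length six. In both cases, all members of the ring meet $W$. This is a contradiction.
\end{proof}

Let $R\neq R_0$ be a relator, and let $C_R$ be the union of the trees $R\cap P$, where $P$ runs over the parents of $R$. These trees meet pairwise, by proposition \ref{pro:known}. So $C_R$ is connected and lies in the $g(R)/6$-neighborhood of any one of them. By lemma \ref{lem:nbhd} it is a tree, and its diameter is less than $g(R)/3$. It follows that the trees $R\cap P$ have a common vertex. In other words, $R$ meets the finite set $I_R$ of vertices that belong to every parent of $R$.

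We order the relators first by their level, then by the cardinality of $I_R$, and then by a fixed enumeration. This is a well-ordering, with least element $R_0$.

\begin{defi}
The \emph{entry} of a relator $R\neq R_0$ is the subgraph
\[E_R=R\cap\bigcup_{A<R}A.\]
We set $E_{R_0}=C_{R_0}=\{o\}$. For every relator $R$, we denote by $N_R$ the closed $g(R)/6$-neighborhood of $C_R$ in $R$. For $x\in X\setminus\{o\}$, we denote by $R(x)$ the least relator that contains $x$.
\end{defi}

Thus $R(x)$ is the unique relator $R$ with $x\in R\setminus E_R$. By lemma \ref{lem:nbhd}, the set $N_R$ is a tree of diameter less than $2g(R)/3$.

\begin{lem}\label{lem:entry}
Every relator $R$ has the following properties.
\begin{itemize}
\item[$1)$] $E_R$ is a tree of diameter less than $g(R)/2$, and $C_R\subseteq E_R\subseteq N_R$.
\item[$2)$] In the tree $E_R$, every point is at distance less than $g(R)/3$ from every point of $C_R$.
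\item[$3)$] If $x\in E_R\setminus C_R$, then $x\neq o$ and $x\in N_{R(x)}\setminus C_{R(x)}$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that $R\neq R_0$. Let $A<R$ be a relator that meets $R$. We claim that $A$ meets every parent of $R$. If $A$ is itself a parent, this is proposition \ref{pro:known}~(4). Otherwise $A$ has the same level as $R$. By lemma \ref{lem:nested}, we only have to consider the case where every parent of $A$ is a parent of $R$. Then $I_R\subseteq I_A$. But $\abs{I_A}\leq\abs{I_R}$ by the choice of the order, so $I_A=I_R$. Since $A$ meets $I_A$, the claim follows.

By proposition \ref{pro:known}~(3), each of the trees $R\cap A$ that make up $E_R$ therefore meets each of the trees $R\cap P$ that make up $C_R$. All these trees have diameter less than $g(R)/6$. Hence $E_R$ is a connected subgraph of the tree $N_R$. Any two of its points are joined through at most three of these trees, and through at most two if one of the points is in $C_R$. This proves (1) and (2).

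Let $x\in E_R\setminus C_R$. Then $x$ lies in no relator of lower level than $R$. So $x\neq o$, the relator $A=R(x)$ has the same level as $R$, and $x\notin C_A$. We have $A<R$, so the tree $A\cap R$ meets a parent of $R$, which is then a parent of $A$ as well. Thus $A\cap R$ contains $x$, meets $C_A$ and has diameter less than $g(A)/6$. This shows that $x\in N_A$.
\end{proof}

An entry may contain almost half of a shortest cycle of its relator. For the ordinary length, a retraction onto the entry therefore need not shorten the remaining edges by a definite factor. We overcome this by a change of weights. Define $w_R:R\to\{\frac12,1\}$ by
\[
w_R(x)=\begin{cases}\frac12&\text{if }x\in N_R\setminus C_R,\\ 1&\text{otherwise,}\end{cases}
\]
and set $w(x)=w_{R(x)}(x)$ for $x\neq o$. We write $\len_R(\alpha)$ and $\len_w(\alpha)$ for the integrals of $w_R$ and $w$ along a path $\alpha$. Both lie between $\frac12\len(\alpha)$ and $\len(\alpha)$. Lemma \ref{lem:entry}~(3) gives
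\begin{equation}\label{eq:weights}
\len_w(\beta)\leq\len_R(\beta)\qquad\text{for every arc }\beta\subseteq E_R.
\end{equation}

\begin{lem}\label{lem:retraction}
For every relator $R$, there is a retraction $r_R:R\to E_R$ with the following property. Let $\alpha$ be a segment, with endpoints $x$ and $y$, of an edge of $R$ that is not in $E_R$. Then the arc $\beta$ from $r_R(x)$ to $r_R(y)$ in $E_R$ satisfies
\[\len_R(\beta)\leq\tfrac23\len_R(\alpha).\]
\end{lem}
\begin{proof}
We write $g,C,E,N$ for $g(R),C_R,E_R,N_R$.

\textbf{Step 1:} Every arc $\beta\subseteq E$ satisfies $\len_R(\beta)<g/3$.\\
If $\beta$ does not meet $C$, then $\len_R(\beta)=\frac12\len(\beta)<g/4$. Otherwise, write $\beta=[u,v]$ and $\beta\cap C=[u',v']$, with $u,u',v',v$ in this order. By lemma \ref{lem:entry}~(2),
\[\len_R(\beta)=\tfrac12\len([u,v'])+\tfrac12\len([u',v])<g/3.\]

\textbf{Step 2:} Every embedded circle $\gamma\subseteq R$ satisfies $\len_R(\gamma)\geq5g/6$.\\
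Set $Z=N\setminus C$. Since $\len_R(\gamma)=\frac12\len(\gamma)+\frac12\len(\gamma\setminus Z)$, it suffices to show that $\gamma\setminus Z$ has length at least $2g/3$.

Suppose first that $\gamma\cap N$ is empty or connected. In the latter case it is an arc, possibly degenerate, in the tree $N$. Along such an arc, the distance to $C$ first decreases at unit speed, then possibly stays zero, and then increases at unit speed. It never exceeds $g/6$. So $\gamma\cap Z$ has length at most $g/3$, as required.

In the remaining case, $\gamma\setminus N$ has at least two components. Each of them forms an embedded circle together with an arc of $N$. Since $N$ has diameter less than $2g/3$, each component is longer than $g/3$.

\textbf{Step 3:} Construction of the retraction.\\
Let $d'$ be the path metric on $R$ with density $w_R$ on $E$ and density $\frac23w_R$ outside $E$. Consider an arc $\alpha'$ that meets $E$ exactly in its two endpoints, and let $\beta'$ be the arc in $E$ between these endpoints. Steps 1 and 2 show that
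\[\tfrac23\len_R(\alpha')\geq\tfrac23\left(\tfrac56g-\tfrac13g\right)=\tfrac13g>\len_R(\beta').\]
Hence a shortest path for $d'$ between two points of $E$ stays in $E$. So $(E,d')$ is a finite metric tree. Such a tree is an injective metric space: every $1$-Lipschitz map into it from a subset of a metric space has a $1$-Lipschitz extension to the whole space (see for instance \cite{Lan13}). We let $r_R:(R,d')\to(E,d')$ be such an extension of the identity of $E$.
\end{proof}

Let $\bar R=R/E_R$ be the graph that is obtained from $R$ by collapsing the entry to a vertex $*$. Its edges still have length one. We use the same letter for a point of $R$ and for its image in $\bar R$.

Given $x\in X$, we set $x_0=x$, and $x_{i+1}=r_{R(x_i)}(x_i)$ as long as $x_i\neq o$. The relators $R(x_i)$ decrease strictly, so this sequence reaches $o$ after finitely many steps. We call it the \emph{descent} of $x$. Define $\pi_R:X\to\bar R$ by
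\[
\pi_R(x)=\begin{cases}x_i&\text{if }R=R(x_i)\text{ for some }i,\\ *&\text{otherwise.}\end{cases}
\]
Then the following sum has only finitely many non-zero terms, and it defines a pseudometric on $X$:
\[D(x,y)=\sum_R d_{\bar R}(\pi_R(x),\pi_R(y)).\]

\begin{pro}\label{pro:quotients}
For all $x,y\in X$, we have $\frac37\,d(x,y)\leq D(x,y)\leq 6\,d(x,y)$.
\end{pro}
\begin{proof}
\textbf{Upper bound:} Let $x$ be a point of a relator $R$. Either $x\in E_R$ and $r_R(x)=x$, or the descent of $x$ consists of $x$ followed by the descent of $r_R(x)$. In both cases $\pi_R(x)=x$ and $\pi_R(r_R(x))=*$, while $\pi_A(x)=\pi_A(r_R(x))$ for all $A\neq R$. Therefore
\begin{equation}\label{eq:recursion}
D(x,y)=d_{\bar R}(x,y)+D(r_R(x),r_R(y))\qquad\text{for all }x,y\in R.
\end{equation}

We show that $D(x,y)\leq6\len_w(\alpha)$ whenever $\alpha$ is a segment of an edge, with endpoints $x$ and $y$. We use transfinite induction on the least relator $R$ that contains this edge. The edge is not in $E_R$, so $\len_w(\alpha)=\len_R(\alpha)$. Let $\beta$ be as in lemma \ref{lem:retraction}. It is a finite concatenation of segments of edges that lie in relators smaller than $R$ (if $R=R_0$, it is a point). The induction hypothesis, \eqref{eq:weights} and lemma \ref{lem:retraction} give
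\[D(r_R(x),r_R(y))\leq6\len_w(\beta)\leq6\len_R(\beta)\leq4\len_w(\alpha).\]
Moreover $d_{\bar R}(x,y)\leq\len(\alpha)\leq2\len_w(\alpha)$, so \eqref{eq:recursion} completes the induction. Summing along a geodesic, we get $D\leq6d$.

\textbf{Lower bound:} Let $\varphi:X\to\R$ be $1$-Lipschitz. For each relator $R$, the function $\varphi_R=\varphi-\varphi\circ r_R$ on $R$ vanishes on $E_R$, so it is a function on $\bar R$. In the notation of lemma \ref{lem:retraction}, we have $\len(\beta)\leq2\len_R(\beta)\leq\frac43\len(\alpha)$. Hence $\varphi_R$ is $\frac73$-Lipschitz on every edge of $\bar R$, and thus on $\bar R$. A telescoping sum along the descent of $x$ shows that
\[\varphi(x)-\varphi(o)=\sum_R\varphi_R(\pi_R(x)).\]
It follows that $\abs{\varphi(x)-\varphi(y)}\leq\frac73D(x,y)$. We apply this to $\varphi=d(\cdot,y)$.
\end{proof}

It remains to pass from the quotients $\bar R$ back to the relators. We say that a point $u\in\bar R$ is \emph{deep} if $d_{\bar R}(u,*)\geq g(R)/20$.

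\begin{lem}\label{lem:deep}
For every relator $R$, there exist a $12$-Lipschitz map $\sigma_R:\bar R\to R$ and a $3$-Lipschitz map $\tau_R:\bar R\to\ell^1$ with $\tau_R(*)=0$, such that
\begin{itemize}
\item $\sigma_R(u)=u$ if $u$ is deep;
\item $d_{\bar R}(u,v)\leq3\norm{\tau_R(u)-\tau_R(v)}_1$ unless $u$ and $v$ are both deep.
\end{itemize}
\end{lem}
\begin{proof}
Write $g=g(R)$ and $h(u)=d_R(u,E_R)=d_{\bar R}(u,*)$. By lemmas \ref{lem:nbhd} and \ref{lem:entry}, the set $U=\{u\in R:h(u)\leq g/5\}$ is a tree. We root it at a point of $E_R$, and we root the tree $U/E_R$ at $*$. For a point $u$ of a rooted tree and $s\geq0$, let $u|_s$ be the point reached by moving a distance $s$ from the root towards $u$, stopping at $u$ if we get there. This is $1$-Lipschitz in each of the variables $u$ and $s$.

If $h(u)\leq g/20$, we set $\sigma_R(u)=u|_{11h(u)}$, computed in $U$. If $h(u)\geq g/20$, we set $\sigma_R(u)=u$. The two formulas agree when $h(u)=g/20$, because $u$ is then within distance $g/2+g/20=11h(u)$ of the root. The map $\sigma_R$ is constant on $E_R$ and $12$-Lipschitz on every edge, so it defines a $12$-Lipschitz map on $\bar R$.

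Next, define $t:\bar R\to U/E_R$ by
\[
t(u)=\begin{cases}u|_{g/5-h(u)}&\text{if }h(u)\leq g/5,\\ *&\text{otherwise,}\end{cases}
\]
where the first expression is computed in $U/E_R$. This map is $2$-Lipschitz, and $t(u)=u$ whenever $h(u)\leq g/10$. Embed the finite tree $U/E_R$ isometrically into $\ell^1$, sending $*$ to $0$, and set $\tau_R=(t,h):\bar R\to\ell^1\oplus_1\R=\ell^1$.

Suppose that $h(u)<g/20$. If $h(v)\leq g/10$, then $d_{\bar R}(u,v)\leq\norm{t(u)-t(v)}_1$. Otherwise $h(v)\geq2h(u)$, and so $d_{\bar R}(u,v)\leq h(u)+h(v)\leq3(h(v)-h(u))$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:structure}]
We set $c_R=\sigma_R\circ\pi_R$, and we define $b(x)=(\tau_R(\pi_R(x)))_R$ in the $\ell^1$-sum of copies of $\ell^1$. Property (1) holds because descents are finite. The left hand side of (2) is at most $15D(x,y)$, and hence at most $90\,d(x,y)$.

For (3), fix $x,y\in X$ and write $M=\max_Rd_R(c_R(x),c_R(y))$. We claim that
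\begin{equation}\label{eq:max}
D(x,y)\leq3\norm{b(x)-b(y)}_1+6M.
\end{equation}
If there is no relator $R$ for which $\pi_R(x)$ and $\pi_R(y)$ are both deep, this follows from lemma \ref{lem:deep}. Otherwise there are finitely many such relators, and we let $R$ be the largest one. By lemma \ref{lem:deep}, the relators larger than $R$ contribute at most $3\norm{b(x)-b(y)}_1$ to $D(x,y)$. The points $x'=c_R(x)$ and $y'=c_R(y)$ are the terms of the descents of $x$ and $y$ that lie in $R\setminus E_R$. So the remaining relators contribute exactly $D(x',y')$, and
\[D(x',y')\leq6\,d(x',y')\leq6\,d_R(x',y')\leq6M.\]
This proves \eqref{eq:max}. By proposition \ref{pro:quotients}, we conclude that $d(x,y)\leq7\norm{b(x)-b(y)}_1+14M$.
\end{proof}

\section{Coarse embeddability into Banach spaces}

In this section, we use theorem \ref{thm:structure} to transfer embeddings from $\Theta$ to $G$. We first prove a quantitative statement, from which we obtain the equivalence in theorem \ref{thm:main} and the formula for the compression. We then turn to expanders, to examples and to the Baum--Connes assembly map.

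\begin{defi}
A family $(\Lambda_n)$ of connected graphs \emph{embeds coarsely} into a Banach space $Y$ if there are $1$-Lipschitz maps $f_n$ from the vertex sets of the $\Lambda_n$ to $Y$, and a non-decreasing function $\rho:[0,\infty)\to\R$ tending to infinity, such that
\[\norm{f_n(u)-f_n(v)}\geq\rho(d_{\Lambda_n}(u,v))\]
for all $n$ and all vertices $u,v\in\Lambda_n$. We call $\rho$ a \emph{control function}. The embedding is \emph{quasi-isometric} if we can take $\rho(t)=ct-C$ with $c,C>0$.

For $1\leq p<\infty$, the \emph{$L^p$-compression} $\alpha_p$ of the family is the supremum of all $\alpha\in(0,1]$ for which there is a coarse embedding into $L^p$ with a control function $ct^\alpha-C$. It is zero if there is no such $\alpha$.
\end{defi}

We apply these notions to the family $\Theta=(\Theta_n)$, and to $G$ through its Cayley graph. We write $L^p(Y)$ for the Bochner space $L^p([0,1];Y)$.

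\begin{pro}\label{pro:transfer}
Suppose that $\Theta$ embeds coarsely into a non-zero Banach space $Y$, with control function $\rho$. Let $1\leq p<\infty$ and $q=\min\{p,2\}$. Then there is a Lipschitz map $F:G\to L^p(Y)$ such that
\[\norm{F(x)-F(y)}\geq\min\bigl\{t^{1/q},\ \rho(t-1)-1\bigr\}\qquad\text{whenever }t=\tfrac1{28}\,d(x,y)\geq1.\]
\end{pro}
\begin{proof}
Sending $v\in\ell^1$ to the function $(i,s)\mapsto 1_{\{s<v_i\}}-1_{\{s<0\}}$ defines a map $J:\ell^1\to L^q(\N\times\R)$ with $\norm{J(v)-J(v')}=\norm{v-v'}_1^{1/q}$. Since $L^2$ embeds isometrically into $L^p$, we may regard $J$ as a map into $L^p$.

Identify each relator $R$ with a component of $\Theta$, and extend the given map affinely over the edges. This gives a $1$-Lipschitz map $f_R:R\to Y$. With $b$ and $c_R$ as in theorem \ref{thm:structure}, we set
\[F(x)=\Bigl(J(b(x)),\ \bigl(f_R(c_R(x))-f_R(c_R(o))\bigr)_R\Bigr)\in L^p\oplus_p\ell^p(Y).\]
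The target embeds isometrically into $L^p(Y)$. If $x$ and $y$ are adjacent, then theorem \ref{thm:structure}~(2) gives $\norm{F(x)-F(y)}\leq90^{1/q}+90$. So $F$ is Lipschitz on $G$.

Let $d(x,y)=28t$ with $t\geq1$. By theorem \ref{thm:structure}~(3), either $\norm{b(x)-b(y)}_1\geq t$, or $d_R(c_R(x),c_R(y))\geq t$ for some $R$. In the first case, $\norm{F(x)-F(y)}\geq t^{1/q}$. In the second case, we move $c_R(x)$ and $c_R(y)$ by at most $1/2$ to vertices of $R$, and we find that $\norm{f_R(c_R(x))-f_R(c_R(y))}\geq\rho(t-1)-1$.
\end{proof}

\begin{theo}\label{thm:main}
Let $\Theta$ satisfy $C'(1/6)$. The following are equivalent:
\begin{itemize}
\item[$1)$] $G(\Theta)$ embeds coarsely into a Hilbert space;
\item[$2)$] $\Theta$ embeds coarsely into a Hilbert space.
\end{itemize}
The same equivalence holds for coarse embeddings into $L^p$, for each $1\leq p<\infty$, for coarse embeddings into some uniformly convex Banach space, and for quasi-isometric embeddings into $L^1$.
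\end{theo}
\begin{proof}
\textbf{1)$\Rightarrow$2):} Restrict the embedding to isometric copies of the $\Theta_n$, which exist by proposition \ref{pro:known}~(1).

\textbf{2)$\Rightarrow$1):} After rescaling, the map in proposition \ref{pro:transfer} is a coarse embedding. If $Y$ is a Hilbert space, then so is $L^2(Y)$. If $Y$ is uniformly convex, then so is $L^2(Y)$, by \cite{Day41}. The space $L^p(L^p)$ is isometric to $L^p$. Finally, if $p=1$ and $\rho$ is affine, then the lower bound in proposition \ref{pro:transfer} grows linearly.
\end{proof}

Proposition \ref{pro:transfer} does not give exponents above $1/\min\{p,2\}$. For the graphs that are used to construct groups without property A, this is no loss, by the random walk argument of Linial, Magen and Naor \cite{LMN02}.

\begin{cor}\label{cor:compression}
Let $1\leq p<\infty$ and $q=\min\{p,2\}$. Then
\[\min\{\alpha_p(\Theta),1/q\}\leq\alpha_p(G(\Theta))\leq\alpha_p(\Theta).\]
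If all degrees in $\Theta$ are at least three and the girths of the $\Theta_n$ are unbounded, then $\alpha_p(G(\Theta))=\alpha_p(\Theta)$.
\end{cor}
\begin{proof}
The two inequalities follow from propositions \ref{pro:transfer} and \ref{pro:known}~(1). For the last statement, we show that $\alpha_p(\Theta)\leq1/q$.

Let $f_n:\Theta_n\to L^p$ be a coarse embedding with control function $ct^\alpha-C$, and let $(Z_t)$ be the stationary simple random walk on $\Theta_n$. The space $L^p$ has Markov type $q$, see \cite{Bal92,NPSS06}. In particular, there is a constant $M$, depending only on $p$, such that
\[\Av\norm{f_n(Z_t)-f_n(Z_0)}^q\leq M^qt\qquad\text{for all }t\in\N.\]
Up to time $t$ equal to half the girth, the distance from the starting point is the same as in the universal cover, so $\Av\,d(Z_t,Z_0)\geq t/3$. Since $d(Z_t,Z_0)\leq t$ and $\alpha\leq1$, it follows that $\Av\,d(Z_t,Z_0)^\alpha\geq t^\alpha/3$. Hence $ct^\alpha/3-C\leq Mt^{1/q}$ for arbitrarily large $t$, and $\alpha\leq1/q$.
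\end{proof}

Gromov's obstruction to coarse embeddability is the presence of a weakly embedded expander. Recall that an \emph{expander} is a sequence $(\Lambda_k)$ of finite connected graphs of bounded degree, whose sizes tend to infinity, for which there is a constant $K$ such that
\begin{equation}\label{eq:poincare}
\Av_{z,z'}\abs{\varphi(z)-\varphi(z')}\leq K\,\Av_{z\sim z'}\abs{\varphi(z)-\varphi(z')}
\end{equation}
for every $k$ and every real function $\varphi$ on the vertices of $\Lambda_k$. Here the first average is over all pairs of vertices, and the second one is over the edges. The expander \emph{embeds weakly} into a family of graphs if the vertex sets of the $\Lambda_k$ can be mapped to vertex sets of members of the family, with a common Lipschitz constant, in such a way that the proportion of vertices in the largest fiber tends to zero.

\begin{theo}\label{thm:expanders}
An expander embeds weakly into $G(\Theta)$ if and only if it embeds weakly into $\Theta$.
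\end{theo}
\begin{proof}
One implication follows from proposition \ref{pro:known}~(1). For the other one, let $u_k:\Lambda_k\to G$ be a weak embedding by $L$-Lipschitz maps. Balls of a given radius in $G$ have a fixed finite size, so $\Av_{z,z'}d(u_k(z),u_k(z'))$ tends to infinity.

For each relator $R$, let $u_{k,R}(z)$ be a vertex of $R$ nearest to $c_R(u_k(z))$. The maps $u_{k,R}$ are $(90L+1)$-Lipschitz. Let $\delta_k>0$ be the minimum, over all $R$, of the proportion of vertices in the largest fiber of $u_{k,R}$. It suffices to show that $\delta_k\to0$.

Fix $k$. For each $R$, choose a vertex $v_R$ with a largest fiber, and set
\[\varphi_R(z)=\max\bigl\{0,\ d_R(c_R(u_k(z)),v_R)-\tfrac12\bigr\}.\]
This function vanishes on a proportion at least $\delta_k$ of the vertices. So \eqref{eq:poincare} gives
\[\delta_k\,\Av_z\varphi_R(z)\leq K\,\Av_{z\sim z'}\,d_R\bigl(c_R(u_k(z)),c_R(u_k(z'))\bigr).\]
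By the triangle inequality, we also have
\[\max_Rd_R\bigl(c_R(u_k(z)),c_R(u_k(z'))\bigr)\leq1+\sum_R\bigl(\varphi_R(z)+\varphi_R(z')\bigr).\]
We apply \eqref{eq:poincare} to the coordinates of $b\circ u_k$ as well. Using first part (3) and then part (2) of theorem \ref{thm:structure}, we obtain
\[\Av_{z,z'}d(u_k(z),u_k(z'))\leq14\left(1+\frac{180KL}{\delta_k}\right).\]
The left hand side tends to infinity, so $\delta_k\to0$.
\end{proof}

The coarsely embeddable groups without property A in \cite{Osa20} are defined by suitable covers of a sufficiently sparse sequence of labelled graphs. Theorem \ref{thm:main} shows that a single homology cover always suffices for coarse embeddability, with no condition on the diameters and without passing to a subsequence. Let $\widehat\Theta_n$ be the cover of $\Theta_n$ that corresponds to the kernel of $\pi_1(\Theta_n)\to H_1(\Theta_n;\Z/2)$, with the induced labelling, and let $\widehat\Theta$ be the disjoint union of these covers.

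\begin{cor}
Suppose that $\Theta$ satisfies $C'(1/6)$ and that the girth $g_n$ of $\Theta_n$ tends to infinity. Then $G(\widehat\Theta)$ embeds coarsely into Hilbert space. If all degrees in $\Theta$ are at least three, then $G(\widehat\Theta)$ does not have property A.
\end{cor}
\begin{proof}
The covers are characteristic. So two paths in $\widehat\Theta$ whose projections differ by a label-preserving automorphism of $\Theta$ differ by a label-preserving automorphism of $\widehat\Theta$. Hence pieces project to pieces. Since the girth does not decrease under covers, $\widehat\Theta$ satisfies $C'(1/6)$.

We embed $\widehat\Theta$ as in \cite{AGS12}. Join a base vertex of $\widehat\Theta_n$ to a vertex $u$ by a path, and let $f_n(u)$ be the set of edges of $\Theta_n$ that the projected path crosses an odd number of times. This set does not depend on the path, and it determines $u$. Moving $u$ along an edge changes $f_n(u)$ by one element. If the symmetric difference $f_n(u)\triangle f_n(v)$ has fewer than $g_n$ elements, then it contains no cycle. It is then an arc, possibly degenerate, which lifts to a path from $u$ to $v$. Therefore
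\[\min\{d(u,v),g_n\}\leq\abs{f_n(u)\triangle f_n(v)}\leq d(u,v).\]
The graphs are finite and $g_n\to\infty$, so the indicator functions of the sets $f_n(u)$ give a coarse embedding of $\widehat\Theta$ into $\ell^2$. Theorem \ref{thm:main} now applies.

By \cite{Wil11}, a sequence of finite graphs of bounded degree, with all degrees at least three and with girth tending to infinity, does not have property A. Property A passes to subspaces, so the last statement follows from proposition \ref{pro:known}~(1).
\end{proof}

We end with a consequence for $K$-theory. By \cite[Theorem 6.1]{STY02}, the Baum--Connes assembly map with coefficients is split-injective for every countable group that embeds coarsely into Hilbert space. Theorem \ref{thm:main} allows us to check this hypothesis on the defining graphs.

\begin{cor}
If $\Theta$ satisfies $C'(1/6)$ and embeds coarsely into Hilbert space, then the Baum--Connes assembly map for $G(\Theta)$ is split-injective, with coefficients in any separable $G(\Theta)$-$C^*$-algebra.
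\end{cor}

\end{document}
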